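\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,esint,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\m}{\mathsf{m}}

\title{Minimal surfaces over curved thin obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}
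\subjclass[2020]{35R35, 49Q05, 35B60}
\keywords{Minimal surface, thin obstacle problem, free boundary, unique continuation}

\begin{document}
\begin{abstract}
We study the thin obstacle problem for minimal surfaces, and for general quasilinear elliptic operators, with curved obstacles and no symmetry. Lipschitz solutions have the optimal $C^{1,1/2}$ regularity whenever the obstacle is $C^{1,\beta}$ with $\beta>1/2$. For analytic data, the whole free boundary is rectifiable and has locally finite Minkowski content.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns minimal surfaces that are held up by an obstacle of codimension two. The problem for graphs goes back to Nitsche \cite{Ni}, Giusti \cite{Giu} and Frehse \cite{Fre}, and the parametric problem to De Giorgi \cite{DG}. Its linearization, the Signorini problem, is by now well understood. Solutions are $C^{1,1/2}$ on each side of the obstacle \cite{AC}, and the structure of the free boundary is described in \cite{ACS,FS18,FrSe}. For linear operators with variable coefficients, optimal regularity is proved in \cite{KRS,RS}, and the rectifiability of the free boundary points of finite order in \cite{AFS}.

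For the area functional, Focardi and Spadaro \cite{FS20} proved that solutions are $C^{1,1/2}$ and that the free boundary is rectifiable, with locally finite measure. They assume that the obstacle is zero and that the solution is even across the thin space. This allows them to use the theory of two-valued minimal graphs \cite{SW}; see \cite{St} for a recent approach to the same setting. Beyond that setting, Fern\'andez-Real and Serra \cite{FRS} obtained $C^{1,1/2-\eps}$ regularity for the parametric problem with curved obstacles. Di Fazio and Spadaro \cite{DS} obtained $C^1$ regularity for general quasilinear operators, and $C^{1,\alpha}$ regularity when the obstacle lies on the boundary of the domain. Abbatiello, Andreucci and Spadaro \cite{AAS} reached the exponent $1/2$ for the boundary problem with radial integrands and zero obstacle, and they list Nitsche's problem with non-constant obstacles as open. For nonlinear boundary obstacle problems, the free boundary has been studied in the plane in \cite{DSV,FSV2}. In higher dimension, Ferreri, Spolaor and Velichkov \cite{FSV1} bound its Hausdorff dimension for a class of such problems.

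Here we remove both the flatness and the symmetry assumption, and we do so for general operators. Let $B_1\subset\R^{n+1}$, $B_1'=B_1\cap\{x_{n+1}=0\}$, $B_1^\pm=B_1\cap\{\pm x_{n+1}>0\}$, and
\[
\cQ v:=\dv A(x,v,\nabla v)+A_0(x,v,\nabla v).
\]
Given $\psi:B_1'\to\R$, we call $u$ a \emph{solution} if it is locally Lipschitz in $B_1$ and
\begin{equation}\label{e:problem}
u\ge\psi\ \text{ on }B_1',\qquad \cQ u\le0\ \text{ in }B_1,\qquad \cQ u=0\ \text{ in }B_1\setminus\Lambda(u)
\end{equation}
in the sense of distributions, where $\Lambda(u):=\{x\in B_1':u=\psi\}$. The \emph{free boundary} $\Gamma(u)$ is the boundary of $\Lambda(u)$ relative to $B_1'$. Minimal graphs correspond to $A=p/\sqrt{1+|p|^2}$ and $A_0=0$. We assume throughout that, for some $\beta\in(1/2,1)$,
\begin{itemize}
\item[(H)] $\psi\in C^{1,\beta}_\loc(B_1')$; on compact subsets of $B_1\times\R\times\R^{n+1}$, the function $A_0(x,z,p)$ is Borel and bounded, $D_pA$ is uniformly positive definite, and $A$, $D_pA$ are $\beta$-H\"older in $(x,z)$ and Lipschitz in $p$.
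\end{itemize}
Obstacles lying over a curved hypersurface reduce to this form by a change of variables.

Our main result is the following; a more detailed version of its second part is Theorem~\ref{t:precise}.

\begin{theorem}\label{t:main}
Let $n\ge1$ and let $u$ be a solution to \eqref{e:problem}. Then
\begin{itemize}
\item[(i)] $u\in C^{1,1/2}_\loc(B_1^+\cup B_1')\cap C^{1,1/2}_\loc(B_1^-\cup B_1')$;
\item[(ii)] if $A$, $A_0$ and $\psi$ are real analytic, $\Gamma(u)$ is $\cH^{n-1}$-rectifiable and has locally finite $(n-1)$-dimensional Minkowski content, hence locally finite $\cH^{n-1}$ measure.
\end{itemize}
\end{theorem}

The range $\beta>1/2$ is sharp. With $\zeta=x_1+i|x_{n+1}|$, the function $-\mathrm{Re}(\zeta^{3/2}\log\zeta)$ is not $C^{1,1/2}$, and near the origin it is a solution for $\cQ=\Delta$ and $\psi=-\pi\max\{-x_1,0\}^{3/2}$. Analyticity cannot be weakened to smoothness in (ii), since $u\equiv0$ is a solution for every $\psi\le0$, and the zero set of a smooth $\psi\le0$ can be any closed set. To our knowledge, (ii) is new even for the Laplacian with an obstacle on a curved analytic hypersurface.

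Combining the theorem with \cite{FRS}, we obtain the same conclusions for the parametric problem, in every dimension.

\begin{corollary}\label{c:param}
Let $\Phi$ be a $C^{2,\beta}$ diffeomorphism of $\R^{n+2}$ such that $\mathcal O=\Phi(\{x_{n+1}=0,\ x_{n+2}\le0\})$ is a minimal hypersurface with edge $\de\mathcal O$. Let $E$ minimize the perimeter with thin obstacle $\mathcal O$ in the sense of \cite{FRS}. Then, near each point of $\de E\cap\de\mathcal O$, $\de E$ is the union of two $C^{1,1/2}$ hypersurfaces with boundary. If $\Phi$ is analytic, the boundary of $\de E\cap\de\mathcal O$ relative to $\de\mathcal O$ is $\cH^{n-1}$-rectifiable and has locally finite measure.
\end{corollary}

The proof proceeds as follows. In Section~\ref{s:alpha} we show that $u$ is $C^{1,\alpha}$ on each side for every $\alpha<1/2$. We use an improvement of flatness near wedges, modelled on the dichotomy of \cite{FRS}. A discrete convexity argument gives the exponent $1/2$ in Section~\ref{s:optimal}.

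The main difficulty is in (ii). By the Cauchy--Kovalevskaya theorem, infinitely many solutions of $\cQ v=0$ contain the obstacle without pressing on it. In the flat symmetric case they play no role. In general there is no reflection that removes them, and $u$ might be approximated by them to infinite order at a free boundary point. Section~\ref{s:uc} excludes this. The argument uses the sign of the force exerted by the obstacle instead of a frequency function. Its starting point, the positivity of the iterated tangential Laplacians of a kernel, comes from the local Hopf lemma of Baouendi and Rothschild \cite{BR}, which Berhanu \cite{Be} extended to linear analytic operators. In the nonlinear case the linearized operator is not analytic. We handle this by removing the force one sphere at a time, and by controlling the errors with a sharp radius of analyticity.

In Section~\ref{s:fb} we define a frequency from the distance between $u$ and a finite dimensional family of Cauchy--Kovalevskaya solutions. We then follow the covering scheme of Naber and Valtorta \cite{NV}, in the form used in \cite{DMSV,FS18}. Uniqueness of blowups and higher regularity of the free boundary are not addressed.

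\section{Preliminaries}

We write $S:=\{x_{n+1}=0\}\simeq\R^n$, $E':=E\cap S$, $E^\pm:=E\cap\{\pm x_{n+1}>0\}$, and $\nabla'$ for the gradient along $S$. A function on $S$ is identified with its product with $\cH^n|_S$. The open $r$-neighbourhood of $E$ in $\R^{n+1}$ is $\cT_r(E)$, and
\[
\|v\|_r:=\Big(\fint_{B_r}|v|^2\Big)^{1/2}.
\]
Subtracting $\psi(x')$ from $u$ preserves (H) and analyticity, so \emph{from now on $\psi=0$}. Then $\cQ u=-\mu$, where $\mu$ is a nonnegative measure concentrated on $\Lambda(u)$.

A \emph{Signorini solution} is an $H^1$ solution $h$ of \eqref{e:problem} with $\cQ=\Delta$ and $\psi=0$. We set
\[
\cF:=\{2m-\tfrac12,\ 2m,\ 2m+1:\ m=1,2,\dots\}.
\]

\begin{theorem}[\cite{AC,ACS}]\label{t:sig}
Let $h\not\equiv0$ be a Signorini solution in $B_1$.
\begin{itemize}
\item[(i)] The odd part of $h$ in $x_{n+1}$ is harmonic, the even part $h^e$ is a Signorini solution, and $\|h\|_{C^{1,1/2}(B_r^\pm)}\le C_r\|h\|_1$ for $r<1$.
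\item[(ii)] For all $r\le 1$ we have $\|h\|_r>0$, and $\lambda_h(r):=r\frac{d}{dr}\log\|h\|_r$ satisfies
\begin{equation}\label{e:almgren}
r\lambda_h'(r)=2\,\|x\cdot\nabla h-\lambda_h(r)h\|_r^2\,/\,\|h\|_r^2 .
\end{equation}
\item[(iii)] If $h$ is even, homogeneous of degree $\lambda>1$, and depends only on $x_1$ and $x_{n+1}$, then $\lambda\in\cF$.
\end{itemize}
\end{theorem}

Formula \eqref{e:almgren} follows from Almgren's identity $(r\de_r)^2\fint_{\de B_r}h^2=4\fint_{\de B_r}(x\cdot\nabla h)^2$, which passes to solid averages by linearity. It shows that $I_h(r):=\log_2(\|h\|_r/\|h\|_{r/2})$, a mean value of $\lambda_h$ on $[r/2,r]$, is nondecreasing.

If $g$ is continuous and harmonic off $S$, its \emph{Cauchy data} are $\bF_g:=(g|_S,\mu_g)$, where $-\Delta g=\mu_g$ is regarded as a distribution on $S$. They depend only on $g^e$. If they vanish on an open subset of $B_1'$, then $g^e\equiv0$ by Cauchy uniqueness and analytic continuation.

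We also use the following comparison estimate. Suppose that $w\ge0$ on $B_1'$ and $\Delta w+\dv\bg+g=-\nu$ in $B_1$, with $\nu\ge0$ concentrated on $\{w=0\}\cap S$. Let $h$ be the Signorini solution with the boundary values of $w$. Testing both problems with $w-h$ gives
\begin{equation}\label{e:comp}
\|w-h\|_{H^1(B_1)}\le C(\|\bg\|_1+\|g\|_1).
\end{equation}

The last result we recall is the $C^{1,\beta}$ estimate of \cite{GG}, combined with the linear Schauder estimate for $v-\ell$.

\begin{theorem}\label{t:schauder}
Let $D_d=B_d(x)$, or $D_d=B_d^\pm(x)$ with $x\in S$, where $\overline{D}_{2d}\subset B_1$. Let $v$ be a Lipschitz solution of $\cQ v=0$ in $D_{2d}$ and let $\ell$ be affine. In the case of a half ball, assume that $v=\ell=0$ on its flat part. Then for $0<\alpha\le1/2$
\[
\sup_{D_d}|\nabla(v-\ell)|+d^\alpha[\nabla v]_{C^{0,\alpha}(D_d)}\le \frac Cd\Big(\fint_{D_{2d}}|v-\ell|^2\Big)^{1/2}+Cd^\beta,
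\]
where $C$ depends on $\alpha$, on the constants in {\rm(H)}, and on bounds for $v$, $\nabla v$ and $\nabla\ell$.
\end{theorem}

\section{$C^{1,\alpha}$ regularity}\label{s:alpha}

In this section and the next, base points range over a fixed compact subset of $B_1$ and radii are small. Constants may depend on this set, on (H), and on the local Lipschitz norm of $u$.

\begin{proposition}\label{p:alpha}
For every $\alpha\in(0,1/2)$, $u\in C^{1,\alpha}_\loc(B_1^\pm\cup B_1')$.
\end{proposition}

A \emph{wedge} is a function $W$ equal to $\sigma_\pm x_{n+1}$ on $\{\pm x_{n+1}\ge0\}$, with $\sigma_+\le\sigma_-$. For $x\in\Lambda(u)$ let
\[
\omega(x,r):=r^{-1}\min_W\|u(x+\cdot)-W\|_r .
\]
The slopes of a minimizing wedge are bounded. We need two lemmas.

\begin{lemma}\label{l:wedge}
As $r\to0$, $\omega(x,r)\to0$ uniformly in $x$.
\end{lemma}

\begin{proof}
Let $x_j\in\Lambda(u)$, $x_j\to\bar x$, $r_j\to0$, and $u_j:=u(x_j+r_j\cdot)/r_j$. Along a subsequence, $u_j$ converges locally uniformly to a Lipschitz function $h$. The associated measures are locally bounded. Hence, testing with a cutoff times $u_j-h$, we see that the convergence is strong in $H^1_\loc$. So $h$ is an entire solution for the operator $\dv A(\bar x,0,\nabla\cdot)$, and $h(0)=0$. It is enough to show that $h$ is a wedge.

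Fix $\xi\in S$ and set $w:=h(\cdot+\xi)-h$. On $\{w>0\}$, the function $h(\cdot+\xi)$ is a solution of the equation and $h$ is a supersolution. Thus $\max\{w,0\}$ is a bounded entire subsolution of a uniformly elliptic equation in divergence form. Suppose that $M:=\sup w>0$. The weak Harnack inequality \cite[Theorem 8.18]{GT} gives $\fint_{B_R}(M-\max\{w,0\})\to0$, so $w(R\,\cdot)\to M$ in $L^1_\loc$ as $R\to\infty$. Any limit $h_\infty$ of $h(R\,\cdot)/R$ then satisfies $\xi\cdot\nabla h_\infty=M$. This gives $h_\infty(-\xi)=-M$, contradicting $h_\infty\ge0$ on $S$.

Therefore $w\le0$ for every $\xi$, and $h$ depends only on $x_{n+1}$. By the equation and ellipticity, $h$ is a wedge.
\end{proof}

\begin{lemma}\label{l:improve}
For $\alpha\in(0,1/2)$ there are $\rho,\eta_0\in(0,1)$ such that, if $\omega(x,r)\le\eta\le\eta_0$ and $r^\beta\le\eta_0\eta$, then $\omega(x,\rho r)\le\rho^\alpha\eta$.
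\end{lemma}

\begin{proof}
Let $\rho$ be small, to be chosen. Suppose that the statement fails for $x_j,r_j,\eta_j$ with $\eta_j\to0$ and $r_j^\beta/\eta_j\to0$. Let $u_j$ be as above, let $W_j$ be an optimal wedge with slopes $\sigma_{j,\pm}$, and put $w_j:=(u_j-W_j)/\eta_j$. Then $\|w_j\|_1\le1$, $w_j\ge0$ on $S$, and
\begin{equation}\label{e:wj}
\dv(\bA_j\nabla w_j+\bg_j)+g_j=\kappa_j\cH^n|_S-\mu_j,\qquad \mu_j\ge0,\quad w_j\mu_j=0 .
\end{equation}
Here $\bA_j=\int_0^1D_pA(x_j,0,\nabla W_j+s\eta_j\nabla w_j)\,ds$ and $|\bg_j|+|g_j|\le Cr_j^\beta/\eta_j$. The constant $\kappa_j\ge0$ is comparable to $m_j:=(\sigma_{j,-}-\sigma_{j,+})/(2\eta_j)$. Testing with $\zeta^2w_j$, for a cutoff $\zeta$, gives
\begin{equation}\label{e:cacc}
\int\zeta^2|\nabla w_j|^2+\kappa_j\int_S\zeta^2w_j\le C_\zeta .
\end{equation}
Along a subsequence, $w_j\rightharpoonup w$ in $H^1_\loc$, and $\bA_j$ converges in $L^2_\loc$ to a constant matrix on each side of $S$. We claim that
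\[
\omega(x_j,\rho r_j)\le(C\rho^{1/2}+o(1))\,\eta_j
\]
with $C$ independent of $\rho$. This is a contradiction once $C\rho^{1/2}<\rho^\alpha$.

Suppose first that $m_j\to\infty$. By \eqref{e:cacc}, $w=0$ on $S$, and $w$ solves an equation with constant coefficients on each side. Its one-sided linearization $\ell$ at $0$ satisfies $\|w-\ell\|_\rho\le C\rho^2$. For large $j$ the function $W_j+\eta_j\ell$ is a wedge, and the claim follows.

Otherwise we may assume $m_j\to m<\infty$. The functions $h_j:=w_j-m_j|x_{n+1}|$ differ from $u_j/\eta_j$ by multiples of $x_{n+1}$. They satisfy \eqref{e:wj} with $\kappa_j=0$, with coefficients that now converge to a single constant matrix. Their limit $h=w-m|x_{n+1}|$ is a supersolution, and it is nonnegative on $S$. It satisfies the complementarity condition by lower semicontinuity in the equation tested with $\zeta^2h_j$. Up to a linear change of variables, $h$ is therefore a Signorini solution.

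Moreover $h(0)=0$. Indeed, if $h(0)=2c>0$, the functions $\max\{c-h_j,0\}$ tend to $0$ in $L^2$ near the origin. They are subsolutions up to vanishing errors, so they tend to $0$ uniformly near the origin \cite[Theorem 8.17]{GT}. This contradicts $h_j(0)=0$.

It follows that the one-sided linearization $W$ of $h$ at $0$ is a wedge. The claim follows if $\|h-W\|_\rho\le C\rho^{3/2}$ with $C$ independent of $m$. For $m\le m_0$ this is Theorem~\ref{t:sig}(i). For $m>m_0$, with $m_0$ large, $h/m$ is close to $-|x_{n+1}|$ in $L^2$. By the same theorem it is close in $C^1(B_{3/4}^\pm)$. Then $\de_{n+1}h$ jumps across $B_{3/4}'$, so $w=h=0$ there, and the estimate for the Dirichlet problem applies to $w$ on each side.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:alpha}]
The two lemmas give $\omega(x,r)\le Cr^\alpha$ by iteration. Hence for each $x\in\Lambda(u)$ there is a wedge $W_x$ with
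\[
\|u(x+\cdot)-W_x\|_r\le Cr^{1+\alpha}.
\]
Comparing two such expansions, the slopes of $W_x$ are $\alpha$-H\"older in $x$.

Let $y$ be at a small distance $d>0$ from $\Lambda(u)$, attained at $x$. If $B_{d/2}(y)$ misses $S$, then $W_x$ is linear there. If it meets $S$, we use \eqref{e:wj} and \eqref{e:cacc} at scale $4d$ around $x$, with the wedge $W_x$ and $\eta=Cd^\alpha$. Since $\mu=0$ in $B_d(y)$, testing \eqref{e:wj} with a bump function in that ball shows that the two slopes of $W_x$ differ by at most $Cd^\alpha$. In both cases Theorem~\ref{t:schauder} gives
\[
|\nabla u-\nabla W_x|\le Cd^\alpha\quad\text{and}\quad[\nabla u]_{C^{0,\alpha}}\le C\qquad\text{in }B_{d/4}(y).
\]
The first bound controls the difference of $\nabla u$ at two points on the same side of $S$ whose distance is at least a fixed multiple of their distances from $\Lambda(u)$. The second bound controls the remaining pairs.
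\end{proof}

\section{Optimal $C^{1,1/2}$ regularity}\label{s:optimal}

By Proposition~\ref{p:alpha}, $\mu$ is the continuous function
\[
\mu=A^{n+1}(x,u,\nabla u^-)-A^{n+1}(x,u,\nabla u^+)
\]
on $B_1'$, where $u^\pm$ are the restrictions of $u$ to the two sides. It is locally comparable to $\de_{n+1}u^--\de_{n+1}u^+$. We introduce the relatively closed set
\[
Z(u):=\{x\in B_1':u(x)=\mu(x)=0\}\supset\Gamma(u).
\]
At $x\in Z(u)$ the function $u$ is differentiable and $\nabla'u(x)=0$.

Let $T_x$ be the upper triangular matrix with positive diagonal such that $T_xT_x^{\mathsf T}$ is the symmetric part of $D_pA(x,0,\nabla u(x))$. It preserves $S$ and is continuous in $x\in Z(u)$. The function
\[
u_x(y):=u(x+T_xy)-\nabla u(x)\cdot T_xy
\]
solves the problem with zero obstacle for an operator of the form
\begin{equation}\label{e:frozen}
\Delta v+\dv a(y,v,\nabla v)+a_0(y,v,\nabla v),\qquad a(0,0,0)=0,\quad D_pa(0,0,0)=0 .
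\end{equation}
Here we have dropped a constant antisymmetric matrix, which does not contribute to the divergence.

\begin{lemma}\label{l:growth}
For $x\in Z(u)$ we have $\|u_x\|_r\le Cr^{3/2}$.
\end{lemma}

\begin{proof}
Proposition~\ref{p:alpha} with $\alpha=\beta/2$ gives $|a(y,u_x,\nabla u_x)|\le C(|y|^\beta+|\nabla u_x|^2)\le C|y|^\beta$. By \eqref{e:comp}, there is a Signorini solution $h$ in $B_r$ with $\|u_x-h\|_r\le Cr^{1+\beta}$. By \eqref{e:almgren}, $\|h\|_{r/2}^2\le\|h\|_r\|h\|_{r/4}$.

Put $r_j=2^{-j}$ and $Y_j:=1+r_j^{-3/2}\|u_x\|_{r_j}$. Since $1+\sqrt{st}\le\sqrt{(1+s)(1+t)}$, we obtain
\[
Y_{j+1}\le\big(1+Cr_j^{\beta-1/2}\big)\sqrt{Y_jY_{j+2}} .
\]
Hence, for suitable uniform $C'$ and $j_0$, the sequence $\log Y_j+C'r_j^{\beta-1/2}$, $j\ge j_0$, is convex. It is $o(j)$, because Proposition~\ref{p:alpha} holds for all $\alpha<1/2$. It is therefore nonincreasing.
\end{proof}

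\begin{proof}[Proof of Theorem \ref{t:main}(i)]
By Lemma~\ref{l:growth}, $\nabla u|_{Z(u)}$ is $1/2$-H\"older. Let $y$ be at a small distance $d>0$ from $Z(u)$, attained at $x$. The connected set $B_d(y)\cap S$ is covered by the disjoint open sets $\{u>0\}$ and $\{\mu>0\}$. So in $B_d(y)$ either $\cQ u=0$, or $u=0$ on $S$.

We apply Theorem~\ref{t:schauder} with $\ell=\de_{n+1}u(x)\,x_{n+1}$ and use Lemma~\ref{l:growth}. This gives $|\nabla u-\nabla u(x)|\le Cd^{1/2}$ and $[\nabla u]_{C^{0,1/2}}\le C$ on each side of $S$ in $B_{d/16}(y)$. We conclude as in Proposition~\ref{p:alpha}. Away from $Z(u)$, Theorem~\ref{t:schauder} applies directly.
\end{proof}

\section{Unique continuation}\label{s:uc}

From now on $A$ and $A_0$ are real analytic. In this section we exclude points of infinite order.

\begin{theorem}\label{t:uc}
Let $0\in Z(u)$. Either $Z(u)$ contains a neighbourhood of $0$ in $S$, or there is an integer $N$ such that $\fint_{B_r'}(u+r\mu)\ge r^N$ for all small $r$.
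\end{theorem}

Adding a dummy tangential variable if needed, we assume in this section that \emph{$n$ is even}. Here $C$ and $c$ denote dimensional constants, while $C_\delta$ may also depend on a parameter $\delta\in(0,1)$. We write $a[v]$ for $a(x,v,\nabla v)$.

We say that $u$ is \emph{$\eps$-flat} if $u$ is continuous, $u(0)=0$, $\|\nabla u\|_{C^{0,1/2}(B_2^\pm)}\le\eps$, and
\begin{equation}\label{e:flat}
\Delta u+\dv a[u]+a_0[u]=-\mu\quad\text{in }B_2
\end{equation}
for a function $\mu\ge0$ on $S$. The coefficients $a,a_0$ are required to be real for real arguments, and holomorphic and bounded by $\eps$ on the complex domain $\{|x|,|z|,|p|<1/\eps\}$. Then $\|\mu\|_{C^{0,1/2}}\le C\eps$.

By Theorem~\ref{t:main}(i) and \eqref{e:frozen}, for every $\eps$ the function $\varrho^{-5/4}u_0(\varrho\,\cdot)$ is $\eps$-flat when $\varrho$ is small. For small $\eps$, the class of $\eps$-flat functions is invariant under
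\begin{equation}\label{e:rescale}
u\mapsto R^{-1}\big(u(x+R\,\cdot)-u(x)\big),\qquad x\in B_1',\quad R\le1/2 .
\end{equation}
We shall estimate a quantity that behaves well under this rescaling:
\[
\m(x,r):=\sup_{B_r'(x)}\big(|\nabla'u|+\mu\big).
\]

\subsection{Changing the force}
Let $u$ be $\eps$-flat. Let $X$ be the space of continuous complex functions on $\overline B_2$ that are $C^{1,1/4}$ on each closed half ball. Let $Y$ be the space of complex $C^{0,1/4}$ functions on $S$ that vanish outside $B_2'$. Fix $\zeta\in C_c^\infty(B_2;[0,1])$ equal to $1$ on $B_1$, and let $\mathcal N$ be the fundamental solution of $-\Delta$. For $\sigma\in Y$ with $\|\sigma\|_Y<1$, consider the equation
\begin{equation}\label{e:fixed}
v=u+\mathcal N*\Big(\dv\big(\zeta(a[v]-a[u])\big)+\zeta(a_0[v]-a_0[u])+\sigma-\zeta\mu\Big).
\end{equation}
By the Schauder estimates in half spaces, for small $\eps$ the right-hand side is a contraction of a ball of dimensional radius in $X$. Its fixed point $V(\sigma)$ is holomorphic in $\sigma$ and real for real $\sigma$. It solves \eqref{e:flat} in $B_1$ with $\sigma$ in place of $\mu$, and $V(\zeta\mu)=u$.

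The derivative $w=DV(\sigma)\tau$ solves the linearization of \eqref{e:fixed}, whose coefficients are $O(\eps)$. Put $q=\frac{n+1}{n}$ and $q^*=\frac{n+1}{n-1}$. Calder\'on--Zygmund operators are bounded on $L^{q,\infty}$, and $\nabla\mathcal N\in L^{q,\infty}$, $\mathcal N\in L^{q^*,\infty}$. Absorbing the $O(\eps)$ terms, we get
\[
\|\nabla w\|_{L^{q,\infty}(B_2)}+\|w\|_{L^{q^*,\infty}(B_2)}\le C\|\tau\|_{L^1(S)} .
\]
In particular,
\begin{equation}\label{e:L1}
\fint_{B_s}|DV(\sigma)\tau|\le Cs^{1-n}\|\tau\|_{L^1}\qquad\text{for }s\le1 .
\end{equation}

Let $[v]_k$ denote the homogeneous term of degree $k$ in the Taylor series of $v$ at $0$. The next lemma gives an almost sharp radius of convergence. Its proof uses exterior complex scaling, a device from spectral theory \cite{Si}.

\begin{lemma}\label{l:radius}
For every $\delta$ the following holds when $\eps$ is small enough. If $\|\sigma\|_Y<1$ and $\sigma,\tau\in Y$ vanish on $B_s'$, $s\le1$, then for $k\ge1$ and real unit vectors $\omega$
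\[
|[V(\sigma)]_k(\omega)|\le C_\delta\, s\Big(\frac{1+\delta}s\Big)^k,\qquad
|[DV(\sigma)\tau]_k(\omega)|\le C_\delta\, s^{1-n}\|\tau\|_{L^1}\Big(\frac{1+\delta}s\Big)^k .
\]
\end{lemma}

\begin{proof}
In $B_s$, $v=V(\sigma)$ solves the homogeneous equation and $w=DV(\sigma)\tau$ solves its linearization. Both are analytic there \cite{Mo}. We rescale $v$ as in \eqref{e:rescale} and normalize $w$ by \eqref{e:L1}. By interior estimates for small perturbations of $\Delta$, and a further dilation by a factor close to $1$, we may assume that $s=1$ and that $v,w$ are bounded by $C_\delta$ in $C^{2,1/4}(\overline B_1)$. Up to renaming $\delta$, it suffices to show that $z\mapsto v(z\omega)$ and $z\mapsto w(z\omega)$ extend holomorphically to $\{|z|<1-\delta\}$ with bound $C_\delta$.

Let $\chi(r)$ be smooth, equal to $1$ for $r\le1-\delta$ and to $0$ near $r=1$. For small real $\lambda$, the map $F_\lambda(x):=e^{\lambda\chi(|x|)}x$ is a diffeomorphism of $\overline B_1$. Pulling back the equation by $F_\lambda$ amounts to replacing $x$ with $F_\lambda(x)$ and $\nabla$ with $DF_\lambda^{-\mathsf T}\nabla$. The resulting equation is holomorphic in $\lambda$ near the rectangle
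\[
\mathcal R=\{|\mathrm{Re}\,\lambda|\le c_\delta,\ |\mathrm{Im}\,\lambda|\le4\},
\]
where $c_\delta$ is chosen so that $J:=1+\lambda r\chi'(r)$ has real part at least $1/2$.

The Laplacian becomes
\[
\Delta_\lambda=\de_\varrho^2+n\varrho^{-1}\de_\varrho+\varrho^{-2}\Delta_{\mathbb S^n},\qquad \varrho=re^{\lambda\chi},\quad\de_\varrho=(e^{\lambda\chi}J)^{-1}\de_r .
\]
The operator $Je^{2\lambda\chi}\Delta_\lambda$ has principal symbol $J^{-1}\xi_r^2+J|\xi_{\mathrm{tan}}|^2$, so it is strongly elliptic. Its Dirichlet problem in $C^{2,1/4}(\overline B_1)$ is therefore Fredholm of index zero. It is also injective: the spherical harmonic component of degree $l$ of a bounded solution is a multiple of $\varrho^l$, which equals $1$ at $r=1$. So it is invertible, uniformly for $\lambda\in\mathcal R$.

For $\eps$ small depending on $\delta$, the contraction principle now gives a solution $v_\lambda$ of the deformed equation with the boundary values of $v$. It is holomorphic in $\lambda$, and it is the unique solution in a ball of radius $C_\delta$. For small real $\lambda$, uniqueness gives $v_\lambda=v\circ F_\lambda$.

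Thus, for each $r\le1-\delta$, the function $\lambda\mapsto v(e^\lambda r\omega)$ extends to $\mathcal R$ with bound $C_\delta$. These extensions fit together into an extension of $v(e^\lambda\omega)$ to $\{\mathrm{Re}\,\lambda<\log(1-\delta),\ |\mathrm{Im}\,\lambda|<4\}$. For very negative $\mathrm{Re}\,\lambda$ it equals $\sum_k[v]_k(\omega)e^{k\lambda}$. It is therefore $2\pi i$-periodic, and it descends to the disc. The same argument, applied to the deformed linearized equation, treats $w$.
\end{proof}

For even $k\ge2$ we set
\[
\nu_k(v):=\fint_{\de B_1\cap S}[v]_k .
\]
The sign of $\mu$ will be used through the following lemma, which is proved in the appendix.

\begin{lemma}\label{l:positive}
There is a dimensional $s_1\in(0,1/4)$ such that the following holds for small $\eps$. If $\tau\in Y$ is nonnegative, with compact support in $B_{2s_1}'\setminus\{0\}$, then for all even $k\ge2$
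\[
\nu_k\big(DV(0)\tau\big)\ge\frac ck\int_S|y|^{1-n-k}\tau(y)\,dy .
\]
\end{lemma}

\subsection{A conditional three-ball inequality}
It is essential in the next statement that $L$ and $\theta$ do not depend on $\delta$.

\begin{proposition}\label{p:three}
There are a dimensional integer $L\ge32$ and a dimensional $\theta\in(0,1)$ with the following property. For every $\delta\in(0,1)$ and every small enough $\eps$, if $u$ is $\eps$-flat, $\kappa>0$ and $0<r\le1/L$, then
\[
\m(0,2)\le e^{-\delta\kappa}\ \text{ and }\ \m(0,r)\le r^\kappa\qquad\Longrightarrow\qquad\m(0,1/L)\le e^{-\theta\kappa}.
\]
\end{proposition}

\begin{proof}
Since $\m\le C\eps$, we may assume that $\kappa$ is large depending on $\delta$. Let $k$ be the largest even integer not exceeding $\kappa/16$. Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,1]$, and supported in $[0,1+\delta)$. For $r/2\le s\le s_1$ set
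\[
\chi_s(y):=\chi(|y|/s),\qquad\mu_s:=(1-\chi_s)\zeta\mu,\qquad v_s:=V(\mu_s),\qquad\tau_s:=-s\,\de_s\mu_s .
\]
Thus $v_s$ is obtained from $u$ by removing the force in $B_s'$. The function $\tau_s$ is nonnegative and supported in $\{s\le|y|<(1+\delta)s\}$, and $-s\de_sv_s=DV(\mu_s)\tau_s$.

Since $\mu(0)\le r$, we have $\mu\le Cs^{1/2}$ on $B_{2s}'$, and hence $[\chi_s\mu]_{C^{0,1/2}}\le C_\delta$. By interpolation,
\begin{equation}\label{e:interp}
\|\mu_s\|_Y\le C_\delta e^{-8\delta k},\qquad\|v_s-u\|_X\le C\|\chi_s\mu\|_Y\le C_\delta\big(\sup_{B_{2s}'}\mu\big)^{1/2}.
\end{equation}
Lemma~\ref{l:radius} gives locally uniform bounds in complex neighbourhoods of $0$. So the Taylor coefficients below depend holomorphically on $\sigma$, and they can be differentiated in $s$.

\emph{Step 1: the inner radius.} Let $\omega\in S$ be a unit vector and $g(z):=\frac d{dz}v_{r/2}(z\omega)$. By Lemma~\ref{l:radius}, $|g|\le C_\delta$ on the disc $|z|\le r/8$. By \eqref{e:interp}, $|g|\le C_\delta r^{\kappa/2}$ on its real diameter. The two-constants theorem gives $|g|\le C_\delta r^{\kappa/4}$ for $|z|\le r/32$. As $r\le1/32$, Cauchy's estimates yield
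\begin{equation}\label{e:inner}
|[v_{r/2}]_j(\omega)|\le C_\delta r^{\kappa/4-2j}\le C_\delta r^{2k}\qquad\text{for }1\le j\le k .
\end{equation}

\emph{Step 2: monotonicity of $\nu_k(v_s)$.} The function $\lambda\mapsto\nu_k(DV(\lambda\mu_s)\tau_s)$ is holomorphic for $|\lambda|<1/\|\mu_s\|_Y$. By Lemma~\ref{l:radius} and the Schwarz lemma, its values at $0$ and $1$ differ by at most
\[
C_\delta e^{-8\delta k}(1+\delta)^ks^{1-n-k}\|\tau_s\|_{L^1}\le C_\delta e^{-6\delta k}\int|y|^{1-n-k}\tau_s .
\]
For large $k$ this is less than half the lower bound in Lemma~\ref{l:positive}. Hence
\[
-s\frac d{ds}\nu_k(v_s)\ge\frac c{2k}\int|y|^{1-n-k}\tau_s .
\]
We integrate against $ds/s$. Note that $\int_{r/2}^{s_1}\tau_s\,ds/s=(\chi_{s_1}-\chi_{r/2})\mu$. Using \eqref{e:inner} at $s=r/2$ and Lemma~\ref{l:radius} at $s=s_1$, we find
\[
\int_{r<|y|<s_1}|y|^{1-n-k}\mu\le C_\delta\,k\,(2/s_1)^k .
\]
Since $\mu\le r^\kappa$ on $B_r'$ and $k$ is large, there is a \emph{dimensional} $C_1$ such that
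\begin{equation}\label{e:mass}
\int_{B_{2s}'}\mu\le(C_1s)^ks^{n-1}\qquad\text{for }r/2\le s\le s_1/2 .
\end{equation}
Fix $\rho:=\frac14\min\{s_1,1/C_1\}$ and an integer $L\ge8/\rho$. Then $\int_{B_{4\rho}'}\mu\le2^{-k}$. By the H\"older continuity of $\mu$,
\begin{equation}\label{e:musmall}
\sup_{B_{2\rho}'}\mu\le C2^{-k/(2n+1)} .
\end{equation}

\emph{Step 3: the trace.} For $1\le j<k$ and a unit vector $\omega\in S$, Lemma~\ref{l:radius}, \eqref{e:inner} and \eqref{e:mass} give
\[
|[v_\rho]_j(\omega)|\le C_\delta r^{2k}+C_\delta\int_{r/2}^\rho\Big(\frac2s\Big)^j(C_1s)^k\,\frac{ds}s\le C_\delta2^{-k}\Big(\frac2\rho\Big)^j .
\]
For $j\ge k$, Lemma~\ref{l:radius} gives $|[v_\rho]_j(\omega)|\le C_\delta(2/\rho)^j$. Summing the series, $|v_\rho-v_\rho(0)|\le C_\delta2^{-k}$ on $B_{\rho/4}'$. By \eqref{e:interp} and \eqref{e:musmall}, $|u|\le C_\delta2^{-k/(4n+2)}$ there. Interpolating with the $C^{1,1/2}$ bound, we obtain
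\[
\m(0,\rho/8)\le C_\delta2^{-k/(12n+6)} .
\]
For large $\kappa$ this is at most $e^{-\theta\kappa}$, with $\theta$ dimensional.
\end{proof}

\subsection{Proof of Theorem \ref{t:uc}}
Set $\vartheta:=\theta/\log(4L)$ and $\delta:=\frac12\theta\vartheta^{8L}$. We may assume that $u$ is $\eps$-flat, with $\eps$ so small that Proposition~\ref{p:three} applies and $\m\le1/2$. We first remove the condition on the largest ball, and show that
\begin{equation}\label{e:prop}
\m(x,4t)\le\m(x,t)^\vartheta\qquad\text{whenever }x\in S,\quad|x|+16Lt\le1 .
\end{equation}
Apply Proposition~\ref{p:three} after the rescaling \eqref{e:rescale} with $R=4Lt$, taking $r=1/(4L)$. For every $\eta\in(0,1)$ we get
\begin{equation}\label{e:cond}
\m(x,t)\le\eta\ \text{ and }\ \m(x,8Lt)\le\eta^\delta\qquad\Longrightarrow\qquad\m(x,4t)\le\eta^\vartheta .
\end{equation}

Fix $\eta_0\in(0,1/2)$ and put $\tilde\m:=\max\{\m,\eta_0\}$. By uniform continuity, \eqref{e:prop} holds for $\tilde\m$ when $t$ is small enough. Suppose that it holds for $\tilde\m$ at radius $t/2$, at all admissible centres, and let $|x|+16Lt\le1$. Any $y\in B_{8Lt}'(x)$ is joined to $x$ by $8L$ steps $x_i\to x_{i+1}$ along a segment, each of length at most $t$. Since $B_{t/2}(x_{i+1})\subset B_{2t}(x_i)$, we have $\tilde\m(x_{i+1},t/2)\le\tilde\m(x_i,t/2)^\vartheta$. Therefore
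\[
\m(x,8Lt)\le\tilde\m(x,t)^{\vartheta^{8L}}\le\tilde\m(x,t)^\delta .
\]
By \eqref{e:cond}, inequality \eqref{e:prop} holds for $\tilde\m$ at radius $t$. By induction it holds at all radii. Letting $\eta_0\to0$ proves \eqref{e:prop}.

Now let $R=1/(32L)$. If $\m(0,2R)=0$, the first alternative of the theorem holds. Otherwise write $\m(0,2R)=e^{-\delta\kappa}$. Suppose that $\m(0,rR)\le r^\kappa$ for some $r\le1/L$. Then Proposition~\ref{p:three} gives $\m(0,R/L)\le e^{-\theta\kappa}$. At most $L$ applications of \eqref{e:prop} give
\[
e^{-\delta\kappa}=\m(0,2R)\le e^{-\theta\vartheta^L\kappa},
\]
which contradicts the choice of $\delta$. Hence $\m(0,rR)>r^\kappa$ for all $r\le1/L$. Since $\nabla'u$ and $\mu$ are H\"older continuous, interpolation turns this into a polynomial lower bound for $\fint_{B_r'}(u+r\mu)$.\qed

\section{The structure of the free boundary}\label{s:fb}

We now prove the following refinement of Theorem~\ref{t:main}(ii). In the first alternative, $\Gamma(u)$ is empty.

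\begin{theorem}\label{t:precise}
Let $u$ be a solution to \eqref{e:problem} with analytic data, normalized so that $\psi=0$. Either $Z(u)=B_1'$, or the following hold.
\begin{itemize}
\item[(i)] For every compact $\mathcal K\subset B_1'$ there is $C$ such that $\cL^{n+1}(\cT_s(Z(u)\cap\mathcal K))\le Cs^2$ for all $s\in(0,1)$.
\item[(ii)] $Z(u)$ is $\cH^{n-1}$-rectifiable.
\item[(iii)] At every $x\in Z(u)$ the order of contact
\[
\lambda(x):=\lim_{r\downarrow0}\frac1{\log r}\,\log\fint_{B_r'(x)}(u+r\mu)
\]
exists and belongs to $[3/2,\infty)$. It belongs to $\cF$ outside a set of Hausdorff dimension at most $n-2$, which is empty if $n=1$.
\end{itemize}
\end{theorem}

It suffices to prove (i)--(iii) near a point of $Z(u)$ that is not interior to $Z(u)$ in $S$. Indeed, $Z(u)$ is then $\cL^n$-negligible near every such point. So the interior of $Z(u)$ has no boundary in $B_1'$, and it is empty or all of $B_1'$.

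We take this point to be $0$, and we assume $T_0=\mathrm{Id}$ after a linear change of variables. The case $n=1$ follows from the case $n=2$ by adding a variable, so we assume $n\ge2$. Let $N$ be given by Theorem~\ref{t:uc} and set $K:=2N+n+5$. Constants may now depend on $u$ and $K$. We work on the set $Z_0:=Z(u)\cap\overline B_{\rho_0}$, where $\rho_0$ is so small that $\|T_x-\mathrm{Id}\|\le1/10$ on $Z_0$. It will be reduced once more below.

\subsection{Approximation by Signorini solutions}
For $x\in Z_0$ put $u_{x,r}:=u_x(r\,\cdot)/r$. By Theorem~\ref{t:main}(i), $|\nabla u_{x,r}|\le Cr^{1/2}$ in $B_1$. With the coefficients of \eqref{e:frozen}, $u_{x,r}$ solves the obstacle problem for
\[
\cQ_{x,r}v:=\Delta v+\dv a(ry,rv,\nabla v)+r\,a_0(ry,rv,\nabla v).
\]
Its force is $\mu_{x,r}(y)=\mu(x+rT_xy)/(T_x)_{n+1,n+1}$.

Let $\cP$ be the space of harmonic polynomials of degree at most $K$ that are odd in $x_{n+1}$. For $p\in\cP$, let $v_p=v_{x,r,p}$ solve $\cQ_{x,r}v_p=0$, with $v_p=0$ and $\de_{n+1}v_p=\de_{n+1}p$ on $S$. By the Cauchy--Kovalevskaya theorem and scaling, there is $\eta_0>0$ such that $v_p$ exists in $B_2$ for $r,\|p\|_1\le\eta_0$. It is uniformly analytic in $(y,r,p)$ and continuous in $x$. At $(r,p)=(0,0)$ we have $v_p=0$, and the differential of $p\mapsto v_p$ is the identity. Hence
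\begin{equation}\label{e:CK}
\|v_0\|_{C^1(B_1)}\le Cr,\qquad\|v_q-v_p-(q-p)\|_{C^1(B_1)}\le C(r+\|p\|_1+\|q\|_1)\|q-p\|_1 .
\end{equation}
We define
\[
e(x,r):=r\min_{p\in\cP,\ \|p\|_1\le\eta_0}\|u_{x,r}-v_{x,r,p}\|_1 .
\]
This function is continuous in $x$. For small $\eta_0$, \eqref{e:CK} shows that $e(x,r)\le Cr^{3/2}$ and that minimizers satisfy $\|p\|_1\le Cr^{1/2}$. With $p_s:=p(s\,\cdot)/s$ we have $v_{x,sr,p_s}=v_{x,r,p}(s\,\cdot)/s$, and $\|p_s\|_1\le\|p\|_1$ for $s\le1$. In particular,
\begin{equation}\label{e:trivial}
e(x,sr)\le s^{-(n+1)/2}e(x,r).
\end{equation}
When $e(x,r)>0$, the normalized Cauchy data of $u$ are
\[
\bF_{x,r}:=\frac r{e(x,r)}\big(u_{x,r}|_S,\ \mu_{x,r}\big).
\]

\begin{lemma}\label{l:approx}
Let $r$ be small. If $e(x,r)=0$, then $u_{x,r}$ and $\mu_{x,r}$ vanish on $B_1'$. Otherwise $\|\bF_{x,r}\|_{L^1(B_{1/4}')}\le C$, and there is a Signorini solution $h=h_{x,r}$ in $B_{1/2}$ with the following properties. Its $H^1$ norm is at most $C$, its odd part is $O(|y|^{K+1})$, and
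\begin{align}
\Big|\frac{e(x,sr)}{e(x,r)}-\|h\|_s\Big|&\le C_sr^{1/2}&&\text{for }s\le1/2,\label{e:norms}\\
|\langle\bF_{x,r}-\bF_h,\varphi\rangle|&\le Cr^{1/2}\|\varphi\|_{C^1}&&\text{for }\varphi\in C_c^1(B_{1/4}';\R^2).\label{e:data}
\end{align}
\end{lemma}

\begin{proof}
The first assertion is clear. Let $p$ be a minimizer, $e=e(x,r)>0$, and $w:=\frac re(u_{x,r}-v_p)$. Then $\|w\|_1=1$, $w=\frac re u_{x,r}$ on $S$, and
\[
\Delta w+\dv\bg+g=-\tfrac re\mu_{x,r},\qquad|\bg|+|g|\le Cr^{1/2}(|w|+|\nabla w|).
\]
Since $w\mu_{x,r}=0$, Caccioppoli's inequality bounds $w$ in $H^1(B_{1/2})$. The trace inequality and the equation tested with a cutoff then bound $\bF_{x,r}$ in $L^1(B'_{1/4})$.

By \eqref{e:comp}, there is a Signorini solution $\hat h$ with $\|w-\hat h\|_{H^1(B_{1/2})}\le Cr^{1/2}$. Let $\hat p\in\cP$ be the Taylor polynomial of its odd part, and set $h:=\hat h-\hat p$. This is a Signorini solution with the same Cauchy data as $\hat h$, which gives \eqref{e:data}. It is orthogonal to $\cP$ in every $L^2(B_s)$.

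In proving \eqref{e:norms} we may assume that $r$ is small depending on $s$, by \eqref{e:trivial}. Then $e(x,sr)$ is the minimum of $r\|u_{x,r}-v_q\|_s$ over $\|q\|_1\le C_sr^{1/2}$. Write $q=p+\frac er\pi$. By \eqref{e:CK},
\[
\tfrac re(u_{x,r}-v_q)=h+\hat p-\pi+O\big(C_sr^{1/2}(1+\|\pi\|_1)\big)\qquad\text{in }L^2(B_{1/2}).
\]
The choice $\pi=\hat p$ gives the upper bound for $e(x,sr)/e$. For the optimal $\pi$, orthogonality and \eqref{e:trivial} give first $\|\pi\|_1\le C_s$, and then the lower bound.
\end{proof}

\subsection{Frequency function}
Radii are now dyadic, that is, powers of $1/2$. We define
\[
I(x,r):=\log_2\frac{e(x,r)}{e(x,r/2)} .
\]

\begin{proposition}\label{p:freq}
For small $\rho_0$ there are $r_1,C_0>0$ such that $\Theta(x,r):=I(x,r)+C_0r^{1/2}$ is well defined for $x\in Z_0$ and $r\le r_1$, and
\[
\tfrac32\le\Theta(x,r/2)\le\Theta(x,r)-r^{1/2},\qquad\Theta(x,r)\le K .
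\]
\end{proposition}

\begin{proof}
Suppose that $I(x,2r)\le K$ and $I(x,r)\le K$, with $r$ small, and let $h=h_{x,2r}$. By \eqref{e:norms}, $\|h\|_{1/2}$ and $\|h\|_{1/4}$ are bounded below. By \eqref{e:almgren}, so is $\|h\|_{1/8}$. Using \eqref{e:norms} again,
\[
I(x,r/2)\le I_h(1/4)+Cr^{1/2}\le I_h(1/2)+Cr^{1/2}\le I(x,r)+2Cr^{1/2}.
\]
This determines $C_0$. By induction, the monotonicity and the upper bound hold for all $r\le r_1$, provided that $r_1$ is small and
\begin{equation}\label{e:start}
I(x,2r_1)<K-1,\qquad I(x,r_1)<K-1 .
\end{equation}

Theorem~\ref{t:uc} and Lemma~\ref{l:approx} give $e(0,r)\ge cr^N$. So there are arbitrarily small $r_1$ with $I(0,2r_1)+I(0,r_1)\le2N+2$. Each term is at least $-(n+1)/2$ by \eqref{e:trivial}. Hence \eqref{e:start} holds at $x=0$, and by continuity it holds on $Z_0$ when $\rho_0$ is small. Finally, $e(x,r)\le Cr^{3/2}$ implies
\[
\Theta(x,0^+)=\lim_{r\to0}\frac{\log e(x,r)}{\log r}\ge\frac32 .\qedhere
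\]
\end{proof}

\subsection{Blowup profiles}\label{s:blow}
Let $\mathcal D:=H^{-n-3}(B_{1/32}';\R^2)$. Both the inclusion and the first derivatives map $L^1$ compactly into this Hilbert space.

Let $x_j\in Z_0$ and $r_j\to0$. By Lemma~\ref{l:approx} and Theorem~\ref{t:sig}, along a subsequence $h_{x_j,r_j}$ converges to a Signorini solution $h$ whose odd part is $O(|y|^{K+1})$. We call $h$ a \emph{blowup}. Moreover $\bF_{x_j,r_j}\to\bF_h$ in $\mathcal D$, together with first derivatives, and
\[
I_h(s)=\lim_j\Theta(x_j,sr_j)\in[3/2,K]\qquad\text{for dyadic }s\le1/2 .
\]
The lower bound on $I_h$ gives $\|h\|_s\le Cs^{3/2}$, and the upper bound gives $h^e\not\equiv0$. Consequently
\begin{equation}\label{e:blow}
\bF_h\text{ is continuous},\qquad\bF_h(0)=0,\qquad\bF_h\text{ vanishes on no open subset of }B_{1/2}' .
\end{equation}
By compactness, it follows that for all small $r$ and all $x\in Z_0$
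\begin{equation}\label{e:twosided}
c\le\|\bF_{x,r}\|_{L^1(B_{1/32}')}\le\|\bF_{x,r}\|_{L^1(B_{1/4}')}\le C .
\end{equation}
In particular, the limit $\lambda(x)$ in Theorem~\ref{t:precise} exists and equals $\Theta(x,0^+)$.

\subsection{Mean-flatness}
The approximating solutions $v_p$ depend on the centre, but the pair $(u|_S,\mu)$ does not. We therefore measure homogeneity on the Cauchy data. For $\xi\in\R^n$ and $\lambda\in\R$ set
\[
D_{\xi,\lambda}(f_1,f_2):=\big((y-\xi)\cdot\nabla f_1-\lambda f_1,\ (y-\xi)\cdot\nabla f_2-(\lambda-1)f_2\big).
\]
Let $M:=2^8$ and $\Omega(x,r):=\Theta(x,Mr)-\Theta(x,r)$, so that $\Omega(x,r)\ge r^{1/2}$. From now on $r\le r_2$, where $r_2$ is small.

\begin{lemma}\label{l:defect}
Let $x_0\in Z_0$, $R=Mr$, and $x=x_0+RT_{x_0}\xi\in Z_0\cap B_r(x_0)$. Then
\[
\|D_{\xi,\Theta(x,R)}\bF_{x_0,R}\|_{\mathcal D}\le C\,\Omega(x,r)^{1/2}.
\]
\end{lemma}

\begin{proof}
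Write $h=h_{x,R}$, $\lambda=\Theta(x,R)$ and $\Omega=\Omega(x,r)$. By \eqref{e:norms}, $I_h(1/2)$ and $I_h(1/8)$ are within $C\Omega$ of $\lambda$. So is $\lambda_h(s)$ for $s\in[1/8,1/4]$. Integrating \eqref{e:almgren} over this interval, we find that $g:=y\cdot\nabla h-\lambda h$ satisfies $\|g\|_{1/8}\le C\Omega^{1/2}$.

The Cauchy data of $g$ are $D_{0,\lambda}\bF_h$. Let $\varphi\in C_c^2(B_{1/16}')$, and let $\zeta(y_{n+1})$ be a cutoff equal to $1$ near $0$. Green's formula gives
\[
\langle\mu_g,\varphi\rangle=-\int g\,\Delta(\varphi\zeta),\qquad 2\int_Sg\varphi=-\int_{B_{1/8}\setminus S}g\,\Delta(|y_{n+1}|\varphi\zeta).
\]
Together with \eqref{e:data}, this shows that $|\langle D_{0,\lambda}\bF_{x,R},\varphi\rangle|\le C\Omega^{1/2}\|\varphi\|_{C^2}$ for test functions supported in $B_{1/16}'$.

Up to constant factors in the two components, $\bF_{x_0,R}$ is the composition of $\bF_{x,R}$ with the affine map $y\mapsto T_x^{-1}T_{x_0}(y-\xi)$. This map intertwines $D_{\xi,\lambda}$ and $D_{0,\lambda}$. It sends $B_{1/32}'$ into $B_{1/16}'$, because $|\xi|\le1/128$. The constant factors are comparable to $e(x,R)/e(x_0,R)$, which is bounded by \eqref{e:twosided}. The lemma follows.
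\end{proof}

\begin{proposition}\label{p:flat}
For $x_0\in Z_0$ and $r\le r_2$ there is an affine $(n-1)$-plane $\Pi\subset S$ such that
\[
\dist(x,\Pi)^2\le Cr^2\,\Omega(x,r)\qquad\text{for all }x\in Z_0\cap B_r(x_0).
\]
\end{proposition}

\begin{proof}
Let $\bF=\bF_{x_0,Mr}$. The map $(\xi,\lambda)\mapsto D_{\xi,\lambda}\bF$ from $\R^{n+1}$ to $\mathcal D$ is affine, with linear part $-(\xi\cdot\nabla\bF+\lambda\bF)$.

For a blowup $h$, the corresponding linear map has rank at least two. Otherwise $\de_i\bF_h=c_i\bF_h$ in $B'_{1/32}$ for all $i$, so $\bF_h=e^{c\cdot y}\bF_h(0)$, which contradicts \eqref{e:blow}. By compactness, for small $r_2$ the second largest singular value of the linear part is at least $c>0$.

Project onto the span of the two leading singular vectors in $\mathcal D$. The projected affine map vanishes on a plane $\tilde\Pi\subset\R^{n+1}$ of dimension $n-1$, and
\[
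\dist((\xi,\lambda),\tilde\Pi)\le C\|D_{\xi,\lambda}\bF\|_{\mathcal D}.
\]
The projection of $\tilde\Pi$ to the variable $\xi$ lies in an $(n-1)$-plane. We conclude by Lemma~\ref{l:defect}.
\end{proof}

For a measure $\nu$ on $S$ let
\[
\beta_\nu^2(x,s):=\inf_\Pi s^{-n-1}\int_{B_s(x)}\dist(y,\Pi)^2\,d\nu(y),
\]
where $\Pi$ ranges over affine $(n-1)$-planes. Let $\hat s$ be the dyadic number in $[5s,10s)$. If $\nu$ is supported in $Z_0$, $x\in Z_0$ and $\hat s\le r_2$, Proposition~\ref{p:flat} gives
\begin{equation}\label{e:beta}
\beta_\nu^2(x,s)\le Cs^{1-n}\int_{B_s(x)}\Omega(y,\hat s)\,d\nu(y).
\end{equation}

\subsection{Rigidity}

\begin{proposition}\label{p:rigid}
For $\eta>0$ and dyadic $\rho$ there is $\delta\in(0,\eta)$ with the following property. Let $x_0\in Z_0$, $r\le r_2$, $E\le K$, and let $F\subset Z_0\cap B_r(x_0)$ satisfy
\[
E-\delta\le\Theta(x,r)\le\Theta(x,Mr)\le E\qquad\text{for all }x\in F .
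\]
Then either $F\subset\cT_{\rho r}(\Pi)$ for an affine $(n-2)$-plane $\Pi$, or $\Theta(x_0,\rho r)\ge E-\eta$ and $\dist(E,\cF)<\eta$.
\end{proposition}

\begin{proof}
Take counterexamples with $\delta_j\to0$, centres $x_j$, radii $r_j$, and $E_j\to E$. Since $r_j^{1/2}\le\delta_j$, the radii tend to $0$. Let $h$ be a blowup along $(x_j,Mr_j)$. Each $F_j$ contains $n$ points, each at distance at least $\rho r_j$ from the affine span of the previous ones. By Lemma~\ref{l:defect}, there are affinely independent points $\xi_1,\dots,\xi_n\in\overline B_{1/128}\cap S$ with $D_{\xi_i,E}\bF_h=0$ in $B_{1/32}'$.

Let $\Pi$ be the $(n-1)$-plane through these points. In $B_{1/32}'$, the pair $\bF_h$ is invariant along $\Pi$. On each side of $\Pi$ it has the form $(c_1d^E,c_2d^{E-1})$, where $d=\dist(\cdot,\Pi)$. By \eqref{e:blow}, $(c_1,c_2)\ne0$ on each side and $\bF_h(0)=0$. Thus $0\in\Pi$, and $D_{0,E}\bF_h=0$.

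By Cauchy uniqueness, $h^e$ is $E$-homogeneous and invariant along $\Pi$. So $E\in\cF$ by Theorem~\ref{t:sig}(iii). The odd part of $h$ contains only homogeneities larger than $K\ge E$. Therefore $\lim_j\Theta(x_j,\rho r_j)=I_h(\rho/M)\ge E$, and the second alternative holds for large $j$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{t:precise}}
Set $d:=n-1$. We use two known results.

The first is the discrete Reifenberg theorem \cite[Theorem 3.4]{NV}. Let $B_{s_i}(x_i)\subset B_2$ be disjoint balls with centres in $B_1$, and let $\nu=\sum s_i^d\delta_{x_i}$. There are dimensional constants $\delta_R$ and $C_R$ such that, if
\[
\int_{B_t(y)}\int_0^t\beta_\nu^2(x,s)\,\frac{ds}s\,d\nu(x)\le\delta_Rt^d\qquad\text{for all }B_t(y)\subset B_2,
\]
then $\nu(B_1)\le C_R$.

The second is the criterion of Azzam and Tolsa \cite{AT}. A Borel set of finite $\cH^d$ measure is rectifiable if the restriction $\nu$ of $\cH^d$ to it satisfies $\int_0^1\beta_\nu^2(x,s)\,ds/s<\infty$ at $\nu$-a.e.\ $x$.

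\subsubsection{Packing}
There are $\eta>0$ and a dimensional $C_P$ with the following property. Let $r\le r_2$, and consider finitely many disjoint balls $B_{t_i/5}(x_i)$, with $x_i\in Z_0\cap B_r(x_0)$ and dyadic $t_i\le r$. Suppose that $\Theta(x_i,Mr)-\Theta(x_i,t_i)\le\eta$ whenever $t_i<r$. Then
\begin{equation}\label{e:pack}
\sum_it_i^d\le C_Pr^d .
\end{equation}

By disjointness, only boundedly many $t_i$ exceed $r/32$. So it is enough to prove that
\begin{equation}\label{e:ind}
\sum\{t_i^d:\ x_i\in B_t(x),\ t_i\le t\}\le5^dC_R\,t^d
\end{equation}
for all $x\in S$ and all dyadic $t\le r/32$. For very small $t$ the sum is empty.

Assume \eqref{e:ind} at all radii up to $t/2$. Covering by smaller balls, and using disjointness for the indices with large $t_i$, we get
\begin{equation}\label{e:rough}
\sum\{t_i^d:\ x_i\in B_s(y),\ t_i\le5s\}\le Cs^d\qquad\text{for all }y\in S,\ s\le4t .
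\end{equation}
Let $\nu=\sum(t_i/5)^d\delta_{x_i}$, with the sum over the indices in \eqref{e:ind}. Note that $\beta_\nu(x_i,s)=0$ unless $B_s(x_i)$ contains another centre. In that case all centres $x_j\in B_s(x_i)$, including $x_i$, have $t_j\le5s$. For $t'\le2t$, \eqref{e:beta}, Fubini's theorem and two applications of \eqref{e:rough} give
\[
\int_{B_{t'}(y)}\int_0^{t'}\beta_\nu^2\,\frac{ds}s\,d\nu\le C\sum_{x_j\in B_{2t'}(y),\ t_j\le5t'}t_j^d\int_{t_j/5}^{t'}\Omega(x_j,\hat s)\,\frac{ds}s\le C\eta\,(t')^d .
\]
Here we used that the sum of $\Omega(x_j,\hat s)$ over dyadic $\hat s\in[t_j,r]$ telescopes and is at most $8\eta$. For small $\eta$, the discrete Reifenberg theorem yields \eqref{e:ind} at radius $t$.

\subsubsection{Minkowski content}
Fix this $\eta$. Let $\rho\le1/M$ be a dimensional dyadic number, to be chosen, and let $\delta$ be given by Proposition~\ref{p:rigid}. For $E\le K$ and $J\in\mathbb N$, let $c(E,J)$ be the least constant such that
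\[
\cL^{n+1}(\cT_s(G))\le c(E,J)\,r^ds^2
\]
whenever $x_0\in Z_0$, $G\subset Z_0\cap B_r(x_0)$, $\Theta(\cdot,Mr)\le E$ on $G$, and $2^{-J}r\le s\le r\le r_2$ are dyadic. It is finite, and it is zero for $E<3/2$. We claim that
\begin{equation}\label{e:rec}
c(E,J)\le C_n\,\rho\,c(E,J)+C_\rho\big(1+c(E-\delta,J)\big),
\end{equation}
with $C_n$ dimensional and $C_\rho$ independent of $E$ and $J$.

We may assume $s\le\rho r$. For $x\in G$, let $t_x$ be the largest dyadic $t\in[s/\rho,r]$ with $\Theta(x,\rho t)<E-\eta$. If there is none, let $t_x=s/\rho$. When $t_x<r$ we have $\Theta(x,t_x)\ge\Theta(x,2\rho t_x)\ge E-\eta$. By Vitali's lemma, $G$ is covered by balls $B_{t_i}(x_i)$, with $t_i=t_{x_i}$, such that the balls $B_{t_i/5}(x_i)$ are disjoint. So \eqref{e:pack} holds.

If $t_i=s/\rho$, the ball contributes at most $C_\rho t_i^ds^2$. Otherwise $\Theta(x_i,\rho t_i)<E-\eta$, and we split $G\cap B_{t_i}(x_i)$ in two parts.

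By Proposition~\ref{p:rigid}, the part where $\Theta(\cdot,t_i)\ge E-\delta$ lies within $\rho t_i$ of a $(d-1)$-plane. It is covered by $C_n\rho^{1-d}$ balls of radius $\rho t_i$ centred on it. It therefore contributes at most $C_n\rho\,c(E,J)\,t_i^ds^2$.

On the other part, $\Theta(\cdot,M\rho t_i)\le E-\delta$. Covering it by $C_\rho$ balls of radius $\rho t_i$, we see that it contributes at most $C_\rho\,c(E-\delta,J)\,t_i^ds^2$. Summing over $i$ proves \eqref{e:rec}.

Choose $\rho$ with $C_n\rho\le1/2$. After finitely many iterations, \eqref{e:rec} bounds $c(K,J)$ independently of $J$. Thus
\begin{equation}\label{e:mink}
\cL^{n+1}\big(\cT_s(Z_0\cap B_r(x_0))\big)\le Cr^ds^2\qquad\text{for }x_0\in Z_0,\ s\le r\le r_2,
\end{equation}
which proves (i).

\subsubsection{Rectifiability}
Let $\nu=\cH^d|_{Z_0}$. By \eqref{e:mink}, $\nu(B_s(x))\le Cs^d$. By \eqref{e:beta} and Fubini's theorem,
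\[
\int\int_0^{r_2/10}\beta_\nu^2(x,s)\,\frac{ds}s\,d\nu(x)\le C\int\sum_{\hat s\le r_2}\Omega(y,\hat s)\,d\nu(y)\le8CK\,\nu(Z_0)<\infty .
\]
The criterion of Azzam and Tolsa gives (ii).

\subsubsection{Order of contact}
The existence of $\lambda(x)\in[3/2,K)$ was shown in Section~\ref{s:blow}. Given $\eta>0$ and any dyadic $\rho$, take $\delta$ from Proposition~\ref{p:rigid}. The set $\{x\in Z_0:\dist(\lambda(x),\cF)\ge2\eta\}$ is a countable union of sets $F$ on which $E-\delta\le\Theta(\cdot,r)\le E$ for all $r\le r_F$, with $E\le K$ and $\dist(E,\cF)\ge\eta$.

For such a set, the first alternative of Proposition~\ref{p:rigid} holds in every small ball. So $F\cap B_r(x)$ is covered by $C_n\rho^{2-n}$ balls of radius $\rho r$. Iterating,
\[
\dim_{\cH}F\le n-2+\frac{\log C_n}{\log(1/\rho)} .
\]
Letting $\rho\to0$ and then $\eta\to0$ proves (iii). This completes the proof of Theorems~\ref{t:precise} and \ref{t:main}.\qed

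\begin{proof}[Proof of Corollary \ref{c:param}]
By \cite[Corollary 1.10]{FRS}, near a contact point one of two cases occurs. In the first, the whole edge is in contact and $\de E$ consists of two $C^{2,\beta}$ hypersurfaces with boundary, so there is nothing to prove.

In the second, in suitable coordinates where the edge is $S\times\{0\}$, the set $\Phi^{-1}(\de E)$ is the graph of a Lipschitz function $u$ with $u\ge0$ on $S$. The surface $\de E$ is minimal away from $\de\mathcal O$, because it does not stick to the minimal obstacle, and it minimizes area under outward variations; see \cite{FRS}. Hence $u$ solves \eqref{e:problem} for the Euler--Lagrange operator of the area in these coordinates. This operator satisfies (H), and it is analytic when $\Phi$ is. Theorem~\ref{t:main} applies.
\end{proof}

\appendix
\section{Positivity of the kernel}

We prove Lemma~\ref{l:positive}; recall that $n\ge2$ is even. By Lemma~\ref{l:radius} with $s=1$, $V(0)$ extends holomorphically to a complex ball of dimensional radius, with a dimensional bound. The linearized operator $\mathsf L$ at $V(0)$ therefore has real analytic coefficients that are within $C\eps$ of those of $\Delta$ on such a ball. The function $w=DV(0)\tau$ solves $\mathsf Lw=-\tau$ in $B_1$.

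Since $n+1$ is odd, Hadamard's fundamental solution \cite[Book II]{Had} of $-\mathsf L$ has no logarithmic term:
\[
G(x,y)=U(x,y)\,\Gamma(x,y)^{(1-n)/2}.
\]
Here $\Gamma$ is the squared geodesic distance of the metric defined by the principal part, and $U$ is analytic. The construction is by majorants. So $U$ and $\Gamma$ are holomorphic and bounded for $|x|,|y|<c$, with dimensional constants. If $c_n$ is the constant in the Newtonian kernel, then for complex $\xi$
\[
U(y+\xi,y)=c_n+O(\eps+|\xi|),\qquad\Gamma(y+\xi,y)=\xi\cdot\xi+O(\eps|\xi|^2+|\xi|^3).
\]

Fix $y\in S$. For $\varrho\in\C$ and $\omega\in\C^n$, with $|\varrho|\le\varrho_0$ and $|\omega|\le64$, define
\[
H(\varrho,\omega):=c_n^{-1}U(y+\varrho\omega,y)\big(1+\varrho^{-2}\Gamma(y+\varrho\omega,y)-\omega\cdot\omega\big)^{(1-n)/2}.
\]
For small $\eps$ and $\varrho_0$ this function is holomorphic, and $|H-1|\le C(\eps+\varrho_0)$. For real $\varrho>0$ and real unit $\omega$, we have $G(y+\varrho\omega,y)=c_n\varrho^{1-n}H(\varrho,\omega)$.

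Expand $H-1=\sum_{d,m\ge0}\varrho^dP_{d,m}(\omega)$, with $P_{d,m}$ homogeneous of degree $m$. On the real unit sphere, $|P_{d,m}|\le C(\eps+\varrho_0)\varrho_0^{-d}64^{-m}$. Write $P_{d,m}$ there as a sum of spherical harmonics $Y_{d,m,l}$ of degrees $l\le m$. This costs a factor polynomial in $m$, so
\begin{equation}\label{e:harm}
\sum_{l\le m}\sup|Y_{d,m,l}|\le C(\eps+\varrho_0)\,\varrho_0^{-d}\,32^{-m}.
\end{equation}

Let $\Delta'$ be the Laplacian of $S$ and let $k=2j$. For a spherical harmonic $Y_l$ of degree $l$,
\[
(\Delta')^j\big(\varrho^{1-n+d}Y_l\big)=b_j(d,l)\,\varrho^{1-n+d-k}Y_l,\qquad b_j(d,l):=\prod_{i=0}^{j-1}\Big[\big(2i+\tfrac n2-d\big)^2-\big(l+\tfrac n2-1\big)^2\Big].
\]
The $i$-th factor equals $(2i+n-1-d+l)(2i+1-d-l)$, and we compare it with the $i$-th factor of $b_j(0,0)$. For $i\ge d+l$ it is positive and no larger than that factor. For $i<d+l$ the ratio is at most $(1+\frac{d+l}{i+1})^2$ in absolute value. Hence, \emph{uniformly in $j$},
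\[
|b_j(d,l)|\le\binom{2(d+l)}{d+l}^2b_j(0,0)\le16^{d+l}\,b_j(0,0).
\]
The series converges in a complex neighbourhood of each small real point other than $y$, so it can be differentiated term by term. By \eqref{e:harm}, if $\eps$ and $\varrho_0$ are dimensionally small and $0<|y|\le\varrho_0/32$, then
\[
(\Delta'_x)^jG(0,y)\ge\tfrac12c_n\,b_j(0,0)\,|y|^{1-n-k}.
\]

By rotation invariance, $\nu_k(v)=(\Delta')^jv(0)/(\Delta')^j|x'|^k$. Also
\[
\frac{b_j(0,0)}{(\Delta')^j|x'|^k}=\prod_{i=0}^{j-1}\frac{(2i+n-1)(2i+1)}{(2i+n)(2i+2)}\ge\prod_{i=0}^{j-1}\Big(\frac{2i+1}{2i+2}\Big)^2\ge\frac1{2k}.
\]
Therefore $\nu_k(G(\cdot,y))\ge\frac{c_n}{4k}|y|^{1-n-k}$.

Finally, $w_0:=w-\int_SG(\cdot,y)\tau(y)\,dy$ solves $\mathsf Lw_0=0$ in $B_c$. By \eqref{e:L1}, its $L^1$ norm there is at most $C\|\tau\|_{L^1}$. The interior analytic estimates for $\mathsf L$ give $|\nu_k(w_0)|\le C^k\|\tau\|_{L^1}$. If $s_1$ is dimensionally small, then $C^k\le\frac{c_n}{8k}(2s_1)^{1-n-k}$ for all $k\ge2$. So this term is absorbed by the main one, and the lemma follows.\qed

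\end{document}
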